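\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\AVR}{AVR}

\begin{document}

\title[Total curvature under lower curvature bounds]{The total curvature of non-collapsed manifolds under lower curvature bounds}
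\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integral of the curvature over a unit ball in a complete $3$-manifold with $\Ric\ge -2$ is bounded in terms of a lower bound for the volume of the ball. This settles the non-collapsed three-dimensional case of a problem of Yau and of its local version, conjectured by Naber. The same estimate holds in every dimension under a lower $\mathrm{PIC}_1$ bound. The proof uses the Ricci flow.

As an application we bound the scale invariant curvature integrals of a $3$-manifold with $\Ric\ge0$ and Euclidean volume growth linearly in its volume deficit. Explicit examples show that the volume assumption cannot be removed from the local estimate.
\end{abstract}

\maketitle

\section{Introduction and main results}

A lower curvature bound limits the amount of positive curvature that a manifold can carry. For surfaces this follows from the Gauss--Bonnet formula, and Petrunin \cite{Pet} showed that $\sec\ge-1$ implies $\int_{B(p,1)}\scal\le C(n)$ in every dimension. Much less is known under a lower Ricci bound. Yau \cite[Problem 9]{Yau} asked whether $r^{2-n}\int_{B(p,r)}\scal$ stays bounded as $r\to\infty$ on a complete manifold with $\Ric\ge0$, and Naber \cite{Nab} conjectured a corresponding estimate on unit balls.

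In this paper we prove such estimates for non-collapsed manifolds, under curvature conditions that are almost preserved by the Ricci flow. Our first main result concerns dimension three.

\begin{mainthm}\label{thm:3}
For every $v_0>0$ there is a constant $C=C(v_0)$ with the following property.

Let $(M^3,g)$ be a complete Riemannian manifold and $p\in M$, with
\[ \Ric\ge-2 \qquad\text{and}\qquad \vol B(p,1)\ge v_0 . \]
Then $\int_{B(p,r)}|\Rm|\,d\mu\le Cr$ for all $r\in(0,1]$.
\end{mainthm}

To state the general result, let $\cC$ be the cone of weakly $\mathrm{PIC}_1$ curvature operators, that is, of those whose product with $\R$ has non-negative isotropic curvature. It contains all $2$-non-negative curvature operators, and it allows negative sectional curvatures. We write $\I$ for the curvature operator of the unit sphere.

\begin{mainthm}\label{thm:n}
For every $n\ge3$ and $v_0>0$ there is a constant $C=C(n,v_0)$ with the following property.

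Let $(M^n,g)$ be a complete Riemannian manifold and $p\in M$, with
\begin{equation}\label{eq:hyp}
\Rm+\I\in\cC \qquad\text{and}\qquad \vol B(p,1)\ge v_0 .
\end{equation}
Then $\int_{B(p,r)}|\Rm|\,d\mu\le Cr^{n-2}$ for all $r\in(0,1]$.
\end{mainthm}

For $n=3$ the cone $\cC$ is defined by $\Ric\ge0$, so Theorem~\ref{thm:3} is a special case. Whether a lower Ricci bound suffices for $n\ge4$ is not decided here.

As a first application we answer Yau's question for $3$-manifolds of Euclidean volume growth. The bound holds on all balls, and it is linear in the deficit of the asymptotic volume ratio $\AVR=\lim_{r\to\infty}\vol B(x,r)/(\omega_nr^n)$.

\begin{maincor}\label{cor:avr}
Let $(M^n,g)$, $n\ge 3$, be complete with $\Rm\in\cC$ and $\AVR\ge v_0>0$. Then
\[ r^{2-n}\int_{B(x,r)}\scal\,d\mu\le C(n,v_0)\,(1-\AVR)\qquad\text{for all } x\in M,\ r>0 . \]
\end{maincor}

We also obtain curvature measures on limit spaces.

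\begin{maincor}\label{cor:measure}
Let $(M_i^n,g_i,p_i)$ be complete manifolds satisfying \eqref{eq:hyp} that converge to $(X,d,p)$ in the pointed Gromov--Hausdorff sense. Then a subsequence of the measures $\scal_{g_i}d\mu_{g_i}$ converges weakly to a locally finite signed measure on $X$, which vanishes on all $\mathcal H^{n-2}$-null sets.
\end{maincor}

Under a lower sectional curvature bound, Petrunin's estimate needs no volume assumption, and by Lebedeva and Petrunin \cite{LP} the limit measure depends only on $X$. Both facts fail in our setting. This is shown by the following elementary examples, for which we claim no priority.

\begin{mainprop}\label{prop:ex}
For every $\alpha\in(0,1)$ there are complete metrics $g_i$ on $\R^3$ with $\Ric_{g_i}\ge-1/i$ that converge to the product of a line and a flat cone of angle $2\pi\alpha$, such that
\[ \int_{B(0,1)}\scal_{g_i}d\mu_{g_i}\longrightarrow 4\pi(\alpha^{-1}-\alpha). \]
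In particular, the constant in Theorem~\ref{thm:3} grows at least like $1/v_0$ as $v_0\to0$.
\end{mainprop}

To the best of our knowledge, the earlier positive results in dimension three involve either a weight or further curvature or structural assumptions. Xu \cite{Xu} bounded the integral of $\scal\cdot|\nabla b|$ on non-parabolic manifolds with $\Ric\ge0$, where $1/b$ is the Green function, and Chen, Xu and Zhang \cite{CXZ} determined its asymptotics under Euclidean volume growth. This weight can be small precisely where the curvature concentrates. Unweighted asymptotic bounds were proved by Zhu \cite{Zhu} for manifolds with a pole, and by Munteanu and Wang \cite{MW} when $\scal$ lies between two positive constants. In all dimensions, Jiang and Naber \cite{JN} proved an $L^2$ curvature bound for non-collapsed manifolds with a two-sided Ricci bound.

We close the introduction with the idea of the proof. Under \eqref{eq:hyp} the metric can be evolved locally by a Ricci flow with $|\Rm|\le C/t$, and we have to show that this flow cannot destroy too much total curvature. We start from the observation of Bamler, Cabezas-Rivas and Wilking \cite{BCW} that the zero order term of
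\[ \cL:=\partial_t-\Delta-\scal , \]
although of critical size, is cancelled exactly by the change of the volume element. An inequality whose failure is a subsolution of $\cL$, up to small errors, is therefore almost preserved in an integral sense. In \cite{BCW} this is applied to lower curvature bounds. We apply it to the inequality $H\le\Gamma\scal$, where $\Gamma$ is a large constant and $H$ solves $\cL H=0$ with part of the initial scalar curvature as data. Up to lower order terms, $\ell=(H-\Gamma\scal)_+$ satisfies
\begin{equation}\label{eq:idea}
\frac{d}{dt}\int\ell\,d\mu_t\le 4\int_{\{\ell>0\}}\rho\,H\,d\mu_t ,
\end{equation}
where $\rho$ is the sum of the $n-2$ lowest Ricci eigenvalues. The integral of $H$ is conserved, so it remains to bound the right-hand side of \eqref{eq:idea}.

Where $\ell>0$, the initial curvature turns out to be spread over at least $n-2$ dimensions. We show in section~\ref{sec:split} that this bounds $t\rho$ \emph{linearly} by the change of the volume ratios of the initial metric at scale $\sqrt t$, and these changes are summable over all scales. In dimension three the linear bound comes from a second conservation law for $\cL$ (see section~\ref{sec:evol}). The required kernel estimates are collected in section~\ref{sec:heat}, and the argument is closed in section~\ref{sec:main} by an extremal choice of $H$. Proposition~\ref{prop:ex} is proved in section~\ref{sec:ex}.

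\section{Evolution inequalities and a conservation law}\label{sec:evol}

\subsection{Background about local Ricci flows}
Throughout the paper, $d$ and $B(x,r)$ refer to the initial metric and $d_x=d(x,\cdot)$. Objects of $g(t)$ carry the subscript $t$. We will use the following local version of \cite[Theorem 2]{BCW}. It is due to Simon and Topping \cite{ST1,ST2} and Hochard \cite{Hoc} for $n=3$, and to Lai \cite{Lai} and Hochard in general. For the volume and distance estimates see \cite{ST1,ST2}.

\begin{thm}\label{thm:flow}
Assume \eqref{eq:hyp}. There are $A,\tau>0$, depending only on $n$ and $v_0$, and a smooth Ricci flow $g(t)$ on $B(p,100)\times[0,\tau]$ with $g(0)=g$, $\Rm+A\,\I\in\cC$ and $|\Rm|\le A/t$. Moreover, for $x,y\in B(p,10)$ and $r\le1$,
\[ \vol_tB_t(x,r)\ge r^n/A,\qquad d(x,y)-A\sqrt t\le d_t(x,y)\le e^{At}d(x,y). \]
\end{thm}

After multiplying $g$ by a constant depending on $n,v_0$ and adjusting $v_0,A,\tau$, we may assume that $\Rm+\I\in\cC$ at all times and that $\tau\le 1$. We fix such a flow until the end of section~\ref{sec:main}. A constant is called \emph{universal} if it depends only on $n$ and $v_0$, and $c,C$ denote positive universal constants. By Shi's estimates and the volume bound, the flow has bounded geometry at scale $\sqrt t$ at time $t$. Note also that $d\mu_t\le C\,d\mu_0$.

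Let $K_{ij}=R_{ijij}$ denote the sectional curvatures in an orthonormal frame. From now on we only use that elements of $\cC$ satisfy
\begin{equation}\label{eq:ric2}
K_{ij}+K_{ik}\ge0\qquad\text{for distinct } i,j,k .
\end{equation}
This implies $\Ric\ge0$. It also implies $|\Rm|\le C\scal$, since $2K_{12}=(K_{12}+K_{13})+(K_{12}+K_{23})-(K_{13}+K_{23})$. If $n\ge4$, the same trick applied to three curvatures with a common index gives $|K_{ij}|\le C\Ric_{ii}$. Along the flow we set
\[ \Ric^*:=\Ric+2(n-1)g,\qquad \cR:=\tr\Ric^*,\qquad \rho:=\lambda_1+\dots+\lambda_{n-2}, \]
where $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of $\Ric^*$. Then
\[ n-1\le\lambda_1\le\rho\le\cR\le C/t,\qquad |\Rm|\le C\cR . \]

\subsection{Inequalities in all dimensions}
Put $\Rm(h)_{ik}=R_{ijkl}h_{jl}$, and let $\nabla_t$ be the metric compatible time derivative. Recall that
\begin{equation}\label{eq:lich}
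\nabla_th=\Delta h+2\Rm(h)
\end{equation}
holds for $h=\Ric$. If $\partial_tw=\Delta w$, then it also holds for $h=\nabla^2w$, and $\nabla_t\nabla w=\Delta\nabla w$. Part (c) of the next lemma is known (cf.~\cite{DSS,CLP}).

\begin{lem}\label{lem:evol}
The following inequalities hold in the viscosity sense.
\begin{enumerate}
\item[(a)] $\cL\cR\ge-4\rho\,\cR$.
\item[(b)] $\cL\rho\ge-C\rho/t$.
\item[(c)] $\cL|h|\le C|h|$ for every symmetric solution $h$ of \eqref{eq:lich}.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $2|\Ric^*|^2\ge(\lambda_{n-1}+\lambda_n)^2\ge\cR^2-2\rho\cR$ and $|\Ric|^2\ge|\Ric^*|^2-4(n-1)\cR$. Hence
\[ \cL\cR=2|\Ric|^2-\scal\cdot\cR\ge-2\rho\cR+(2n-8)(n-1)\cR\ge-4\rho\cR . \]

(b) It suffices to show that $\Rm(\Ric)_{ii}\ge-C\rho/t$ for $i\le n-2$, in an eigenframe of $\Ric$. For $n\ge4$ this follows from $|K_{ij}|\le C\lambda_i\le C\rho$. For $n=3$ let $a_1\le a_2\le a_3$ be the eigenvalues of $\Ric$. Then $2\Rm(\Ric)_{11}=(a_2-a_3)^2+a_1(a_2+a_3)$ and $|a_1|\le\rho$.

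(c) If $h$ is diagonal with entries $h_i$, then
\begin{multline*}
(n-2)\big(\scal|h|^2-2\langle\Rm(h),h\rangle\big)\\
=\sum_i\sum_{\substack{j<k\\ j,k\ne i}}(K_{ij}+K_{ik})(h_j+h_k-h_i)^2+2(n-3)\sum_kh_k^2\sum_{\substack{i<j\\ i,j\ne k}}K_{ij}.
\end{multline*}
This is non-negative under \eqref{eq:ric2}. Apply it to $\Rm+\I$ and use Kato's inequality.
\end{proof}

\subsection{The three-dimensional case}
The next identity lets us transport a bound for $\Ric(\nabla w,\nabla w)$ along the flow with errors that are quadratic in $\nabla^2w$.

\begin{lem}\label{lem:cons}
Let $n=3$ and $\partial_tw=\Delta w$. Set $V=\nabla w$, $h=\nabla^2w$ and
\[ q:=\Ric(V,V)+|h|^2-(\tr h)^2 . \]
Then $\cL q=\dv Y$ for a vector field $Y$ with $|Y|\le C|h||\nabla h|$.
\end{lem}

\begin{proof}
We have $q=\dv Z$ for $Z=h(V)-(\tr h)V$. Every vector field satisfies
\[ \partial_t\dv Z=\dv(\nabla_tZ+\Ric(Z))-\langle\nabla\scal,Z\rangle,\qquad \Delta\dv Z=\dv(\Delta Z-\Ric(Z)). \]
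So $\cL q=\dv Y$, where $Y=(\nabla_t-\Delta)Z-2E(Z)$ and $E=\frac12\scal g-\Ric$. By \eqref{eq:lich},
\[ (\nabla_t-\Delta)Z=2\Rm(h)(V)-2\langle\Ric,h\rangle V+h*\nabla h . \]
Substituting $\langle\Ric,h\rangle=\frac12\scal\tr h-\langle E,h\rangle$, we find
\[ Y_i=2R_{ijkl}h_{jl}V_k-2(\tr h)\Ric_{ik}V_k+2(E_{kl}V_i-E_{ki}V_l)h_{kl}+(h*\nabla h)_i . \]
By the Ricci identity, the tensor $R_{ijkl}V_l$ has norm at most $2|\nabla h|$. This controls the first two terms. In dimension three $R_{ijkl}=\epsilon_{ija}\epsilon_{klb}E_{ab}$, so for $i\neq l$ the numbers $E_{kl}V_i-E_{ki}V_l$ are, up to sign, components of the same tensor. This controls the third term.
\end{proof}

\section{Heat kernel and Harnack estimates}\label{sec:heat}

For $x\in B(p,10)$ there is a smooth function $\tilde d_x$ on $B(p,10)\times(0,\tau]$ with
\begin{equation}\label{eq:dtilde}
\sqrt t\le\tilde d_x-d_x\le C\sqrt t,\qquad |\nabla^{j+1}\tilde d_x|+\sqrt t\,|\nabla^j\partial_t\tilde d_x|\le C_jt^{-j/2}\quad(j\ge0).
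\end{equation}
Indeed, $d_x$ oscillates by at most $C\sqrt t$ on $g(t)$-balls of radius $\sqrt t$. So we can patch its values together, using a partition of unity at scale $\sqrt t$ for each dyadic time and a dyadic partition of unity in time. After adding a large multiple of $\sqrt t$, we may also assume that $\tilde d_x$ and $\tilde d_x^{\,2}$ are supersolutions of the heat equation.

Fix a smooth domain $B(p,8)\subset\Omega\subset B(p,9)$. Let $G(y,t;x,s)$ be the Dirichlet kernel of $\cL$ on $\Omega$, and put $G_x=G(\cdot,\cdot\,;x,0)$. The following is a local form of the Gaussian estimate of \cite{BCW}; see also \cite{LT}.

\begin{lem}\label{lem:kernel}
We have $\int G_x\,d\mu_t\le1$ and
\begin{equation}\label{eq:gauss}
G_x(y,t)\le Ct^{-n/2}e^{-d^2(x,y)/Ct}.
\end{equation}
Moreover, there is a universal $D\geq 1$ such that $\int_{B(x,Dr)}G_x\,d\mu_{2r^2}\ge\frac9{10}$ for $x\in B(p,1)$ and $r\le c$.
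\end{lem}

\begin{proof}
Since $\partial_td\mu_t=-\scal d\mu_t$, every smooth $\phi\ge0$ satisfies
\[ \frac d{dt}\int\phi\,G_x\,d\mu_t\le\int(\partial_t\phi+\Delta\phi)\,G_x\,d\mu_t , \]
with equality if $\phi$ has compact support in $\Omega$. Taking $\phi=1$ gives the first claim. Taking $\phi=e^{k\tilde d_x}$ with $k>0$ gives $\int e^{kd_x}G_x\,d\mu_t\le e^{C(k\sqrt t+k^2t)}$. Optimizing $k$, we see that $G_x(\cdot,t)$ has mass at most $Ce^{-s^2/Ct}$ outside $B(x,s)$. The mean value inequality at scale $\sqrt t$ now yields \eqref{eq:gauss}. Finally, a cut-off function of $\tilde d_x$ shows that $\int G_x\,d\mu_t\ge1-C\sqrt t$ for $x\in B(p,1)$.
\end{proof}

We will also use the parabolic Harnack inequality, chained over dyadic times and along geodesics. Let $2s\le t\le c$, and let $f>0$ satisfy $|\partial_tf-\Delta f|\le Cf/t'$ on $\Omega$ at all times $t'\in[s/2,t]$. Then
\begin{equation}\label{eq:harnack}
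f(z,s)\le C(t/s)^Ce^{Cd^2(y,z)/t}f(y,t)\qquad\text{for } y,z\in B(p,3).
\end{equation}
This applies to $\cR$ and to the kernel $G$.

\begin{lem}\label{lem:weak}
There is a universal $T\ge16$ such that for $x\in B(p,1)$, $r\le c$, $t\le2r^2$ and $y\in B_{Tr^2}(x,r)$,
\[ \int\rho\,G_x\,d\mu_t\le C(r^2/t)^C\rho(y,Tr^2). \]
\end{lem}

\begin{proof}
Let $t'=Tr^2$ and $z\in B(x,1)$. Bounded geometry gives $G(z,4t;z,t)\ge ct^{-n/2}$. So by \eqref{eq:harnack} and \eqref{eq:gauss}, for large universal $T$,
\[ G(y,t';z,t)\ge c(t/t')^Ct^{-n/2}e^{-Cd^2(x,z)/t'}\ge c(t/t')^CG_x(z,t). \]
By Lemma~\ref{lem:evol}(b), $t^C\rho$ is a supersolution of $\cL$. This bounds the integral over $B(x,1)$. The remaining integral is at most $C\le C\rho(y,t')$, by \eqref{eq:gauss}.
\end{proof}

The next lemma will prevent curvature from concentrating in codimension three.

\begin{lem}\label{lem:mono}
For every $\gamma>0$ there is $\eps_0=\eps_0(n,v_0,\gamma)>0$ with the following property. For all $x\in B(p,1)$ and $r\le c$ there is a power of two $\eps\in[\eps_0,\frac14]$ such that
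\[ \eps^3\,\cR(y,4\eps^2r^2)\le\gamma\,\cR(x,r^2)\qquad\text{for all } y\in B(x,r). \]
\end{lem}

\begin{proof}
By \eqref{eq:harnack} there is a universal $C_0$ with $\cR(y,r^2/4)\le C_0\cR(x,r^2)$ for $y\in B(x,r)$.

\emph{Claim.} For each $\eps\in(0,\frac14]$ there is $\delta=\delta(n,v_0,\eps)>0$ such that $r^2\cR(x,r^2)\le\delta$ implies $\eps^2\cR(y,4\eps^2r^2)\le C_0\cR(x,r^2)$ for all $y\in B(x,r)$.

Suppose not, and take counterexamples with $a_i=r_i^2\cR(x_i,r_i^2)\to0$. Then $r_i\to0$. Rescale the flows by $r_i^{-2}$. By \eqref{eq:harnack}, the curvature is $O(a_i)$ at bounded distance from $x_i$, locally uniformly for times in $(0,\frac12]$. So a subsequence converges to a complete flat flow of Euclidean volume growth, which is $\R^n$. By \eqref{eq:lich}, the tensors $a_i^{-1}\Ric^*$ subconverge smoothly to a solution $F\ge0$ of the heat equation with $2\dv F=\nabla\tr F$. By the Widder representation theorem \cite{Aro}, $F$ is the heat flow of a non-negative matrix valued measure $F_0$. Hence
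\[ \partial_t(t\tr F)=\tr F+2t\,\partial_j\partial_kF_{jk}=\int\frac{e^{-|z-y|^2/4t}}{2t(4\pi t)^{n/2}}(z-y)_j(z-y)_k\,d(F_0)_{jk}(z)\ge0 \]
at every point $(y,t)$. At the limit $y$ of the points $y_i$ this gives $4C_0\le4\eps^2\tr F(y,4\eps^2)\le\frac14\tr F(y,\frac14)\le\frac14C_0$. This contradiction proves the claim.

Now choose a power of two $\eps_1\le\min\{\frac14,\gamma/C_0\}$, and let $\delta$ be the corresponding constant. If $r^2\cR(x,r^2)\le\delta$, take $\eps=\eps_1$. Otherwise $\eps^3\cR(y,4\eps^2r^2)\le C\eps r^{-2}\le C\eps\delta^{-1}\cR(x,r^2)$, and we take $\eps$ with $C\eps\le\gamma\delta$.
\end{proof}

\section{Ricci eigenvalues and volume ratios}\label{sec:split}

By Laplacian comparison for the initial metric,
\[ \m_x:=\big(\tfrac n2+n\,d_x^2\big)\,d\mu_0-\tfrac14\Delta d_x^2 \]
is a non-negative measure. It dominates a fixed multiple of the total variation of $\frac n2\,d\mu_0-\frac14\Delta d_x^2$. For a large universal constant $L$, to be fixed in Proposition~\ref{prop:split}, we define
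\[ P(x,r):=r^2+r^{-n}\int_Me^{-d_x^2/Lr^2}\,d\m_x . \]
This quantity is controlled by the Gaussian volume ratio $v_x(s)=\int_M(4\pi s)^{-n/2}e^{-d_x^2/4s}d\mu_0$. Indeed, integration by parts gives
\[ \int_M(4\pi s)^{-n/2}e^{-d_x^2/4s}\,d\m_x\le-s\,v_x'(s)+Cs\qquad\text{for } s\le1 . \]
Integrating against $ds/s$, we obtain for $r\le c$
\begin{equation}\label{eq:P}
P(x,r)\le C\big(v_x(Lr^2/4)-v_x(Lr^2)\big)+C'r^2,\qquad \sum_{k\ge0}P(x,2^{-k}r)\le C ,
\end{equation}
where $C'$ is also universal. The second bound uses $v_x\ge0$ and $v_x(0+)=1$.

The main result of this section is a Ricci flow analogue of the sharp cone-splitting theorem of Cheeger, Jiang and Naber \cite{CJN}. As there, it is essential that the conclusion is linear in $\eta$.

\begin{prop}\label{prop:split}
There are universal constants $L$, $C_1$, and for each $\eps\in(0,1)$ a constant $C_\eps=C_\eps(n,v_0)$, with the following property. Let $x\in B(p,1)$, $r\le c$ and $1\le m\le n$. Suppose that $B(x,r)$ contains more than $C_1\eps^{1-m}$ points $x_i$ with mutual distances at least $\eps r$ and with $P(x_i,r)\le\eta$. Then there is a point $y\in B_{Tr^2}(x,r)$ with
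\[ r^2\lambda_m(y,Tr^2)\le C_\eps\,\eta . \]
\end{prop}

\begin{proof}
We may assume that $\eta$ is small in terms of $\eps$, since $\cR\le C/t$. Rescale the flow by $r^{-2}$, and put $\kappa=r^2\le\eta$ and $R=1/r$. Now $\Rm+\kappa\I\in\cC$ and $\Ric^*=\Ric+2(n-1)\kappa g$, and we consider times $t\le T$. The rescaled measures $\m_i=(\frac n2+n\kappa d_{x_i}^2)d\mu_0-\frac14\Delta d_{x_i}^2$ satisfy $\int e^{-d_{x_i}^2/L}d\m_i\le\eta$. Let $\zeta$ be a smooth cut-off function that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

Let $a\ge1$ be a large universal constant, determined in Steps 2 and 3, and let $\sigma=\sigma(n,v_0,\eps)\in(0,1)$ be determined in Step 4. We will take $L$ to be a large universal multiple of $a$.

\medskip
\emph{Step 1: Initial data.} We construct functions $u_i^0$, supported in $B(x,2R+1)$, with
\begin{equation}\label{eq:u0}
|\nabla u_i^0|\le C(1+d_x),\qquad |u_i^0-\tfrac14d_{x_i}^2|\le C\sqrt\sigma\ \text{ on } B(x,1),
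\end{equation}
such that each difference $w_0=u_i^0-u_j^0$ satisfies
\begin{align}
\int e^{-d_x^2/a}\,d|\nabla^2w_0|&\le C\eta &&\text{if } n\ge4,\label{eq:init4}\\
\int e^{-d_x^2/a}\big(|\nabla^2w_0|^2+\Ric^*(\nabla w_0,\nabla w_0)\big)d\mu_0&\le C_\eps\eta &&\text{if } n=3.\label{eq:init3}
\end{align}
In the region $\{d_x\ge R/2\}$ it suffices to bound the unweighted integrals by a power of $R$. The weight then reduces their contribution to $O(\kappa)$.

Let $n\ge4$, and take $u_i^0=\frac14\zeta(d_{x_i}/R)\,d_{x_i}^2$. The Hessian of $d_{x_i}^2$ is a measure with non-positive singular part. Consider $S=(\frac12+\kappa d_{x_i}^2)g-\frac14\nabla^2d_{x_i}^2$, whose trace is $\m_i$. Off the cut locus, $\nabla d_{x_i}$ is an eigenvector of $S$ with non-negative eigenvalue. By \eqref{eq:ric2} and the second variation formula, any two of the other $n-1\ge3$ eigenvalues have non-negative sum. Thus $|S|\le C\m_i$, and \eqref{eq:init4} follows. This use of Hessian comparison follows \cite{DSS,CLP}.

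Let $n=3$. Here we adapt the Bochner argument of Cheeger and Colding \cite{CC}. Let $p_s$ be the heat kernel of the fixed complete metric $g(0)$. If one of its arguments lies in $B(x,3R)$ and $s\le R^2$, then by \cite{LY,Dav}
\[ p_s\ge cs^{-3/2}e^{-Cd^2/s},\qquad p_s+\sqrt s\,|\nabla p_s|+s|\Delta p_s|\le Cs^{-3/2}e^{-d^2/Cs}. \]
Put $f=\frac14d_{x_i}^2$, $u=e^{\sigma\Delta}f-\frac32\sigma$ and $b=\frac32-\Delta u$. On $B(x,3R)$ the kernel bounds give
\[ |u-f|\le C\sqrt\sigma(1+d_x),\qquad|\nabla u|\le C(1+d_x),\qquad|b|\le C_\eps(1+d_x). \]
The measure $b_0=\frac32-\Delta f$ satisfies $|b_0|\le C\m_i$, and we have $b=e^{\sigma\Delta}b_0$ and $f-u=\int_0^\sigma e^{s\Delta}b_0\,ds$. So for $a'\geq 1$ and $L\ge Ca'$, Fubini's theorem yields
\begin{equation}\label{eq:L1}
\int_{B(x,3R)}e^{-d_x^2/a'}\big(|b|+|u-f|+|\nabla(u-f)|\big)d\mu_0\le C\eta .
\end{equation}
Since $|\nabla f|^2=f$ almost everywhere, we also have
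\[ \big||\nabla u|^2-u\big|\le C(1+d_x)|\nabla(u-f)|+|u-f| . \]
Bochner's formula reads
\[ |\nabla^2u-\tfrac12g|^2+\Ric(\nabla u,\nabla u)=\tfrac12\Delta(|\nabla u|^2-u)+\langle\nabla b,\nabla u\rangle+\tfrac12b . \]
By \cite{CC} there is a smooth cut-off $\chi$, equal to $1$ on $B(x,R)$ and supported in $B(x,2R)$, with $R|\nabla\chi|+R^2|\Delta\chi|\le C$. Multiply the formula by $\chi\,p_{Ca}(x,\cdot)$ and integrate the first two terms on the right by parts. Using \eqref{eq:L1}, with $a'$ a large multiple of $a$, and $\kappa\le\eta$, we get
\[ \int_{B(x,R)}e^{-d_x^2/a}\big(|\nabla^2u-\tfrac12g|^2+\Ric^*(\nabla u,\nabla u)\big)d\mu_0\le C_\eps\eta . \]
Set $u_i^0=\chi u$. The integral of $|\nabla^2w_0|^2+\Ric(\nabla w_0,\nabla w_0)$ over $M$ equals $\int(\Delta w_0)^2\le C_\eps R^5$. As $\Ric^*\ge0$, we obtain \eqref{eq:init3}.

\medskip
\emph{Step 2: Evolution.} Let $u_i$ solve $\partial_tu_i=\Delta_{g(t)}u_i$ on $\Omega$ with initial values $u_i^0$ and zero boundary values. For $z\in B(x,5R)$, compare $u_i$ with the barriers $u_i^0(z)\pm C\big((1+d_x(z))\tilde d_z+\tilde d_z^{\,2}\big)$. Together with interior estimates, this gives
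\begin{equation}\label{eq:lip}
|u_i-u_i^0|\le C(1+d_x)\sqrt t,\qquad|\nabla u_i|\le C(1+d_x)\qquad\text{on } B(x,5R).
\end{equation}

Call a function \emph{negligible} if it is $O((\kappa t)^l)$ for every $l$. Since $\scal\ge-C\kappa$, the Dirichlet heat kernel is at most $CG$. So by \eqref{eq:gauss}, $u_i$ and all its derivatives are negligible where $\frac52R\le d_x\le5R$. Fix $i\ne j$ and put
\[ w=\zeta(\tilde d_x/R-2)(u_i-u_j),\qquad V=\nabla w,\qquad h=\nabla^2w . \]
Then $w$ has compact support in $\Omega$, and it solves the heat equation up to an error that is negligible together with its derivatives. By Lemma~\ref{lem:evol}(c) and the maximum principle,
\[ |h|\le C\int G_{z'}\,d|\nabla^2w_0|(z')+\text{a negligible term}. \]
(For $n\ge4$, mollify $w_0$ first. The error is absorbed by the barriers $C_l(\kappa t)^l$ with $l$ large.) Now \eqref{eq:gauss} and interior estimates for \eqref{eq:lich} give
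\begin{equation}\label{eq:h}
\big(|h|+\sqrt t\,|\nabla h|\big)(z,t)\le Ct^{-n/2}\int e^{-d^2(z,z')/Ct}\,d|\nabla^2w_0|(z')+C\kappa .
\end{equation}
If $a$ is large enough, Step 1 implies that at universally bounded distance from $x$, and for $t\in[\sigma,T]$,
\begin{equation}\label{eq:hsmall}
|h|+|\nabla h|\le C_\eps\eta\quad\text{if } n\ge4,\qquad\quad |h|+|\nabla h|\le C_\eps\sqrt\eta\quad\text{if } n=3 .
\end{equation}

\medskip
\emph{Step 3: The linear bound.} We claim that
\begin{equation}\label{eq:linear}
\int_{B_T(x,1)}\Ric^*(V,V)\,d\mu_T\le C_\eps\eta .
\end{equation}
For $n\ge4$ this follows from \eqref{eq:lip}, \eqref{eq:hsmall} and $|\Ric(V)|\le C|\nabla h|$.

For $n=3$ consider the weight
\[ \phi=\exp\big(-\beta(t)(1+\tilde d_x^{\,2})\big),\qquad\beta(t)=e^{C_2(\sqrt t-\sqrt T)} . \]
If the universal constant $C_2$ is large, then \eqref{eq:dtilde} gives
\[ -Ct^{-1/2}e^{-cd_x^2}\le(\partial_t+\Delta)\phi\le0,\qquad\phi+|\nabla\phi|\le Ce^{-cd_x^2}. \]
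Square \eqref{eq:h}, apply the Cauchy--Schwarz inequality and integrate. For large $a$, \eqref{eq:init3} and \eqref{eq:lip} then yield
\begin{equation}\label{eq:L2}
\int e^{-cd_x^2}\big(|h|^2+t|\nabla h|^2+\kappa|V|^2\big)d\mu_t\le C_\eps\eta\qquad\text{for all } t\in(0,T].
\end{equation}
The function $q$ of Lemma~\ref{lem:cons} satisfies $q\ge-2|h|^2-2\kappa|V|^2$. So by that lemma and \eqref{eq:L2},
\[ \frac d{dt}\int\phi\,q\,d\mu_t\le\int\big(q\,(\partial_t+\Delta)\phi+C|\nabla\phi||h||\nabla h|\big)d\mu_t+C\kappa\le C_\eps\eta\,t^{-1/2}. \]
By \eqref{eq:init3} we have $\int\phi q\,d\mu_0\le C_\eps\eta$. Hence a bound of the same form holds at time $T$. Since $0\le\Ric^*(V,V)\le q+2|h|^2+4\kappa|V|^2$, the claim follows from \eqref{eq:L2}.

\medskip
\emph{Step 4: Non-degeneracy.} Let $l=d(x_i,x_j)\in[\eps,2]$. By \eqref{eq:u0} and \eqref{eq:lip},
\[ w(x_j,\sigma)-w(x_i,\sigma)\ge\tfrac12l^2-C\sqrt\sigma\ge\tfrac14l^2 \]
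if $\sigma=c\eps^4$. As $d_\sigma(x_i,x_j)\le2l$, we have $|V|\ge\eps/8$ at time $\sigma$ at some point at bounded distance from $x$. Now $|\nabla V|=|h|$ and $|\nabla_tV|\le C|\nabla h|$ there. So for small $\eta$, \eqref{eq:hsmall} gives $|V|\ge\eps/10$ on $B_T(x,1)$ at time $T$.

There are at most $C\eps^{-n}$ points $x_i$. By \eqref{eq:linear} we can therefore choose one point $y\in B_T(x,1)$ such that the vectors $\xi_i=\nabla u_i(y,T)$ satisfy
\[ |\xi_i|\le C,\qquad|\xi_i-\xi_j|\ge\eps/10,\qquad\Ric^*(\xi_i-\xi_j,\xi_i-\xi_j)\le C_\eps\eta\qquad\text{for all } i\ne j . \]
Project the $\xi_i$ to the span of the first $m-1$ eigenvectors of $\Ric^*$. If $C_1$ is large, two of the projections are within $\eps/20$ of each other. The difference of the corresponding vectors has a component of length at least $\eps/20$ in the span of the remaining eigenvectors. Thus $\lambda_m(y,T)\le C_\eps\eta$.
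\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Almost preservation of the total curvature}
Fix a small universal $r_0>0$ and set $r_k=2^{-k}r_0$ and $t_k=2r_k^2$. Chan and Lee \cite{CL} used the kernel $G$ to bound the curvature at positive times by averages of the initial curvature. The following theorem is an estimate in the opposite direction.

\begin{thm}\label{thm:key}
For all $k\ge0$,
\[ \int_{B(p,r_k)}\cR\,d\mu_0\le C\,r_k^n\,\cR(p,4r_k^2). \]
\end{thm}

\begin{proof}
We will choose positive constants $N,\gamma,\delta,K$, in this order, depending only on $n$ and $v_0$. The constants $c,C$ below do not depend on $\gamma,\delta,K$. Constants $C_\gamma$ may depend on $\gamma$.

\medskip
\emph{Step 1: An extremal measure.} Let $\omega$ be the restriction of $\cR\,d\mu_0$ to $B(p,1)$, and put $\vartheta_k(x)=\sum_{j\ge k}P(x,r_j)$. By \eqref{eq:P} we have $0\le\vartheta_{k+1}\le\vartheta_k\le C$. Define
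\[ \Lambda_0:=\sup\bigg\{e^{-K\theta}\,\frac{\omega\big(B(y,r_k)\cap\{\vartheta_k\le\theta\}\big)}{r_k^n\,\cR(y,4r_k^2)}\ \bigg|\ y\in B(p,1),\ k\ge0,\ \theta\ge0\bigg\}. \]
This is finite, since $g$ is smooth and $\cR\ge1$. As $\vartheta_k\le C$, it suffices to prove that $\gamma\Lambda_0\le\omega_n$, where $\omega_n$ is the volume of the Euclidean unit ball. Assume the contrary.

Choose $(y_0,k_0,\theta_0)$ realizing at least half of the supremum, and put $\Lambda=e^{K\theta_0}\Lambda_0$. Cover $B(y_0,r_{k_0})$ by boundedly many balls of radius $r_{k_0}/3$. We find a Borel set
\[ Z\subset B(p,1)\cap B(y_0,r_{k_0})\cap\{\vartheta_{k_0}\le\theta_0\} \]
of diameter less than $r_{k_0}$ such that the total mass of $\nu:=\omega|_Z$ satisfies
\begin{equation}\label{eq:top}
|\nu|\ge c\,\Lambda\,r_{k_0}^n\,\cR(y_0,4r_{k_0}^2).
\end{equation}
For $x\in Z$ write $m_k(x)=\nu(B(x,r_k))$, so that $m_{k_0}(x)=|\nu|$. By the definition of $\Lambda_0$,
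\begin{equation}\label{eq:frost}
m_k(x)\le\Lambda\,r_k^n\,\cR(x,4r_k^2)\qquad\text{for } k\ge k_0 .
\end{equation}

For $k\ge k_0$ let $U_k=Z\cap\{\vartheta_{k+2}>\theta_0-\delta\}$. These sets decrease with $k$, and $\vartheta_{k_0}\le\theta_0$ on $Z$. So
\begin{equation}\label{eq:smallsum}
\sum_{k\ge k_0}P(x,r_k)\,\mathbf 1_{U_k}(x)\le\delta .
\end{equation}
Cover $Z\cap B(x,r_k)$ by boundedly many balls of radius $r_{k+2}$ centered in this set. The definition of $\Lambda_0$ and \eqref{eq:harnack} give
\begin{equation}\label{eq:dropped}
\nu\big(B(x,r_k)\setminus U_k\big)\le Ce^{-K\delta}\Lambda\,r_k^n\,\cR(x,r_k^2)\le\tfrac14\gamma\Lambda\,r_k^n\,\cR(x,r_k^2).
\end{equation}
The second inequality is our choice of $K$ in terms of $\gamma$ and $\delta$.

\medskip
\emph{Step 2: A stopping scale.} Call an index $k\ge k_0$ \emph{doubling} for $x\in Z$ if $N^jm_j(x)\le N^km_k(x)$ for all $k_0\le j\le k$. Let $k(x)$ be the first doubling index with
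\begin{equation}\label{eq:light}
m_k(x)\le\gamma\Lambda\,r_k^n\,\cR(x,r_k^2).
\end{equation}
For $\nu$-almost every $x$ we have $r_k^{-n}m_k(x)\to\omega_n\cR(x,0)$. Since $\gamma\Lambda>\omega_n$, the index $k(x)$ is finite almost everywhere, provided that $N>2^n$. We claim that for a suitable universal $N$,
\begin{equation}\label{eq:source}
\int_Z\int_{t_{k(x)}}^{t_{k_0}}\int_\Omega\rho\,G_x\,d\mu_t\,dt\,d\nu(x)\le C_\gamma\,\delta\,|\nu| .
\end{equation}

First consider an index $i\geq k_0$ at which \eqref{eq:light} fails for $x$, and put
\[ \bar P_i(x)=\frac1{m_i(x)}\int_{B(x,r_i)\cap U_i}P(\cdot,r_i)\,d\nu . \]
By \eqref{eq:dropped} and Markov's inequality, the set
\[ W=B(x,r_i)\cap U_i\cap\{P(\cdot,r_i)\le4\bar P_i(x)\} \]
has $\nu(W)\ge\frac12m_i(x)$. Let $\eps$ be given by Lemma~\ref{lem:mono} for $x$, $r_i$ and the constant $\gamma/2C_1$. By \eqref{eq:frost}, each ball of radius $\eps r_i$ centered in $W$ has $\nu$-measure at most
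\[ \frac{\gamma}{2C_1}\,\eps^{n-3}\Lambda\,r_i^n\,\cR(x,r_i^2)<\frac{\eps^{n-3}}{C_1}\,\nu(W). \]
So a maximal $\eps r_i$-separated subset of $W$ has more than $C_1\eps^{3-n}$ points. Proposition~\ref{prop:split} with $m=n-2$ gives a point $y\in B_{Tr_i^2}(x,r_i)$ with $r_i^2\rho(y,Tr_i^2)\le C_\gamma\bar P_i(x)$. By Lemma~\ref{lem:weak} there is thus a universal $N_0\ge1$ such that
\begin{equation}\label{eq:bk}
b_k(x):=\int_{t_{k+1}}^{t_k}\int_\Omega\rho\,G_x\,d\mu_t\,dt\le C_\gamma\,N_0^{k-i}\,\bar P_i(x)\qquad\text{for all } k\ge i .
\end{equation}

We set $N=2^{n+1}N_0$. Given $k_0\le k<k(x)$, let $i\le k$ be the last doubling index. It exists because $k_0$ is doubling. Then \eqref{eq:light} fails at $i$, and $i$ maximizes $N^jm_j(x)$ over $k_0\le j\le k$. In particular $m_i(x)\ge N^{k-i}m_k(x)$. So \eqref{eq:bk} implies
\[ b_k(x)\le C_\gamma\sum_{i=k_0}^k\frac{2^{-(n+1)(k-i)}}{m_k(x)}\int_{B(x,r_i)\cap U_i}P(\cdot,r_i)\,d\nu . \]
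The integral of $1/m_k$ with respect to $\nu$ over a ball of radius $r_k/2$ is at most $1$. Hence $\int_{B(x',r_i)}m_k^{-1}\,d\nu\le C2^{n(k-i)}$ for every $x'\in Z$. By Fubini's theorem and \eqref{eq:smallsum},
\[ \int_Z\sum_{k_0\le k<k(x)}b_k(x)\,d\nu(x)\le C_\gamma\sum_{i\ge k_0}\sum_{k\ge i}2^{-(k-i)}\int_{U_i}P(\cdot,r_i)\,d\nu\le C_\gamma\,\delta\,|\nu| . \]
This is \eqref{eq:source}.

\medskip
\emph{Step 3: The integral estimate.} Let $\hat H=\int G_x\,d\nu(x)$, and let $D$ be as in Lemma~\ref{lem:kernel}. Suppose that $k=k(x)$ and $y\in B(x,Dr_k)$. We apply \eqref{eq:gauss}, the doubling property, \eqref{eq:light} and \eqref{eq:harnack}, in this order, to get
\begin{equation}\label{eq:insert}
\hat H(y,t_k)\le Cr_k^{-n}\sum_{j=0}^{k-k_0}e^{-c4^j}m_{k-j}(x)\le Cr_k^{-n}m_k(x)\le\Gamma\,\cR(y,t_k),
\end{equation}
where $\Gamma=C_3\gamma\Lambda$ and $C_3$ is universal.

Choose $k_1$ so large that $Z'=\{k(x)\le k_1\}$ has $\nu(Z')\ge\frac9{10}|\nu|$. For $t\le t_{k_0}$ define
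\[ H(\cdot,t)=\int_{Z'\cap\{t_{k(x)}\le t\}}G_x(\cdot,t)\,d\nu(x),\qquad\ell=(H-\Gamma\cR)_+ . \]
The function $\ell$ vanishes for $t<t_{k_1}$, and $\ell(\cdot,t)$ has compact support in $\Omega$. Between the times $t_k$ we have $\cL H=0$. There Lemma~\ref{lem:evol}(a) gives $\cL(H-\Gamma\cR)\le4\rho\,\Gamma\cR\le4\rho H$ on $\{\ell>0\}$. The zero order term of $\cL$ cancels against the derivative of $d\mu_t$, so
\[ \frac d{dt}\int\ell\,d\mu_t\le4\int\rho\,H\,d\mu_t . \]
At time $t_k$ the function $\ell$ jumps by at most the jump of $H$, and only on the set $\{\hat H>\Gamma\cR\}$. By \eqref{eq:insert} and Lemma~\ref{lem:kernel}, its integral jumps by at most $\frac1{10}\nu(\{k(x)=k\})$. Together with \eqref{eq:source} this gives
\[ \int\ell\,d\mu_{t_{k_0}}\le\tfrac1{10}|\nu|+C_\gamma\,\delta\,|\nu|\le\tfrac15|\nu| , \]
where the last inequality is our choice of $\delta$ in terms of $\gamma$.

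By Lemma~\ref{lem:kernel}, the integral of $H(\cdot,t_{k_0})$ over $B=B(y_0,(D+1)r_{k_0})$ is at least $\frac{81}{100}|\nu|$. Using $H\le\Gamma\cR+\ell$, \eqref{eq:harnack} and \eqref{eq:top}, we conclude that
\[ \tfrac12|\nu|\le\Gamma\int_B\cR\,d\mu_{t_{k_0}}\le C\gamma\Lambda\,r_{k_0}^n\,\cR(y_0,4r_{k_0}^2)\le C_4\,\gamma\,|\nu| \]
with $C_4$ universal. For $\gamma=1/(4C_4)$ this is a contradiction.
\end{proof}

\subsection{Proofs of the results in the introduction}

\begin{proof}[\bf Proof of Theorems~\ref{thm:3} and \ref{thm:n}]
Since $|\Rm|\le C\cR\le C/t$, Theorem~\ref{thm:key} gives the assertion for all $r$ below a universal radius. By volume comparison, the same holds with $p$ replaced by any point of $B(p,1)$. A covering argument gives the remaining radii.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:avr}]
The assumptions and the conclusion are scale invariant. So we may take $x=p$ and $r=r_k$, with $k$ as large as we like. By Bishop--Gromov, $\AVR\le v_z\le1$ for every $z\in M$. Hence \eqref{eq:P} gives
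\[ P(z,r_k)\le\eta:=C(1-\AVR+r_k^2). \]
For a small universal $\eps$, the ball $B(p,r_k)$ contains an $\eps r_k$-separated set with at least $c\eps^{-n}>C_1\eps^{1-n}$ points. Proposition~\ref{prop:split} with $m=n$ and \eqref{eq:harnack} give $r_k^2\cR(p,4r_k^2)\le C\eta$. Now apply Theorem~\ref{thm:key} and let $k\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:measure}]
By Theorem~\ref{thm:n} and volume comparison, the total variation of $\scal_{g_i}d\mu_{g_i}$ on $B(x,r)$ is at most $C(n,v_0,s)\,r^{n-2}$ for $x\in B(p_i,s)$ and $r\le1$. This gives weak compactness. The bound passes to the limit and implies the last assertion.
\end{proof}

\section{The role of the volume bound}\label{sec:ex}

\begin{proof}[\bf Proof of Proposition~\ref{prop:ex}]
In cylindrical coordinates $(s,\theta,z)$ on $\R^3$ consider
\[ g=F^{-1}ds^2+s^2d\theta^2+\alpha^{-2}F\,dz^2 , \]
where $F=F(s)>0$ is smooth and even, with $F(0)=1$. The Ricci tensor is diagonal. Its eigenvalue is $-F'/s$ in the $\theta$-direction and $-(sF')'/2s$ in the other two directions. Since $d\mu=\alpha^{-1}s\,ds\,d\theta\,dz$,
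\begin{equation}\label{eq:ex}
\int_{\{s\le s_0,\ 0\le z\le1\}}\scal\,d\mu=\frac{2\pi}\alpha\big(1-F(s_0)-s_0F'(s_0)\big).
\end{equation}
Let $\zeta$ be the cut-off function from section~\ref{sec:split}. For small $\delta>0$ take
\[ F(s)=\alpha^2+(1-\alpha^2)\,\zeta(|s|)\,\frac{\log(s^2+\delta^2)}{\log\delta^2}. \]
On $\{s\le1\}$ we have $F'\le0$ and $(sF')'\le0$, so $\Ric\ge0$ there. Elsewhere $|\Rm|=O(1/|\log\delta|)$. As $\delta\to0$ we have $\alpha^2-o(1)\le F\le1$, and $F\to\alpha^2$ smoothly away from $s=0$. So the metrics are complete and converge to $\alpha^{-2}ds^2+s^2d\theta^2+dz^2$, which has cone angle $2\pi\alpha$ along the axis.

By \eqref{eq:ex}, the measures $\scal d\mu$ converge to $2\pi(\alpha^{-1}-\alpha)$ times the length measure of the axis. This proves the formula. The volume of $B(0,1)$ tends to $\frac43\pi\alpha$, which gives the last assertion.
\end{proof}

Smoothing the same limit space by product metrics yields the density $4\pi(1-\alpha)$ on the axis, which is strictly smaller. So the measure in Corollary~\ref{cor:measure} depends on the approximating sequence.

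\end{document}
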